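\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bD{{\mathbb D}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cK{{\mathcal K}}
\newcommand\cS{{\mathcal S}}
\newcommand\p{{\mathbf p}}
\newcommand\ve{\varepsilon}
\newcommand\ga{\gamma}
\newcommand\ka{\kappa}
\newcommand\ze{\zeta}
\newcommand\dz{\frac{d\zeta}{2\pi\mathrm i}}
\newcommand\dzp{\frac{d\zeta'}{2\pi\mathrm i}}
\newcommand\psum{\sideset{}{'}\sum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
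\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Finite time large deviations]{Exact Finite Time Large Deviations of the Current for the Open Symmetric Exclusion Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the large deviation function of the integrated current, at any macroscopic time, for the symmetric simple exclusion process on a segment between two reservoirs. The result covers the joint law of the currents through finitely many bonds and every product initial measure with a step profile. The generating function is given by a closed system of nonlinear integral equations, with one unknown for each billiard trajectory between two steps. We solve the system near equilibrium and prove that the resulting power series converges for all densities and all counting fields.
\end{abstract}
\maketitle

\section{Introduction}

A diffusive system between two reservoirs forgets its initial state in a macroscopic time of order one. Over much longer times, the additivity principle of Bodineau and Derrida \cite{BD} describes the fluctuations of the current by a time independent variational problem. For the symmetric exclusion process, De Masi and Olla \cite{DO} proved that this problem gives the rate function of the current in the quasi-static limit, where the jump rates are of order $N^{2+\alpha}$ with $\alpha>0$.

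At $\alpha=0$ this reduction is lost, because density and current are tied by the continuity equation. The Macroscopic Fluctuation Theory \cite{MFT1,MFT2} expresses the rate function as a minimum over space-time paths. The optimal path solves two coupled nonlinear parabolic equations, one forward and one backward in time. In this article we obtain the value of this problem for the symmetric exclusion process on a finite segment.

Here is the simplest case. Particles jump at rate $N^2$ on $\{1,\dots,N-1\}$, the reservoirs have densities $\rho_-$ and $\rho_+$, and the system starts in equilibrium with the right reservoir. Let $Q$ be the net number of particles that enter from the left up to time $T$. We prove that
\[
 \lim_{N\to\infty}\frac1N\log\bE\, e^{\lambda Q}=f_T(\omega),\qquad
 1+\omega=(1-\rho_-+\rho_-e^{\lambda})(1-\rho_++\rho_+e^{-\lambda}),
\]
where $f_T$ is holomorphic in $\bC\setminus(-\infty,-1]$. Near $\omega=0$ it is given by
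\begin{equation}\label{eq:f}
 f_T(\omega)=\frac12\sum_{n\in\bZ}\int_{\Gamma_n}\Big(1-\frac{2n}{\ze}\Big)\log\big(1+Y_n(\ze)\big)\dz .
\end{equation}
Here $\Gamma_n$ is the line $\re\ze=2n-\delta$ oriented upwards, $0<\delta\le\frac12$, and the $Y_n$ solve
\begin{equation}\label{eq:Yn}
 Y_n(\ze)=\frac{4\omega(1+\omega)}{(1+2\omega)^{2n}}
 \exp\Big\{\frac{\ze^2-4n\ze}{4T}
 +2\sum_{m\ne n}(n-m)\int_{\Gamma_m}\frac{\ze\log(1+Y_m(\ze'))}{\ze'(\ze'-\ze)}\dzp\Big\}.
\end{equation}
Each Taylor coefficient of $f_T$ is obtained from finitely many iterations of \eqref{eq:Yn}. In the variable $(\sqrt{1+\omega}-1)/(\sqrt{1+\omega}+1)$ the series converges for all real $\lambda$ and all densities.

The general result is Theorem \ref{thm:main}. It allows any initial profile with finitely many steps and any finite number of currents. There is then one function $Y$ for each billiard trajectory that starts at a step and reaches an observed bond at time $T$. Two such functions interact through the intersection number of their trajectories.

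The two ends of the time axis were known. For long times, Derrida, Dou\c cot and Roche \cite{DDR} and Bodineau and Derrida \cite{BD} found $T\log^2(\sqrt{1+\omega}+\sqrt\omega)$. For short times the segment looks infinite. The line with one step was solved by Bethe ansatz in \cite{DG1,IMS} and by inverse scattering in \cite{MMS}. Closed equations for joint currents on the line are in \cite{GRB}. The formula for the half-line was inferred in \cite{GMMSB} and derived by a reflection in \cite{SSJS}, and quenched data at half filling are treated in \cite{McC}. Inverse scattering had been applied to related problems on the line in \cite{KLD,BSM}, and rigorously in \cite{Tsai}. All these solutions concern infinite systems. For a segment at finite time, Suzuki and Sasamoto \cite{SS} computed the variance for exclusion and the full generating function for non-interacting particles. To our knowledge the full generating function for exclusion was not known.

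Our result has two limitations. The reservoirs are constant in time and the initial law is a product measure, so the non-equilibrium stationary state and deterministic initial data are not covered. Also, we solve the integral equations only near equilibrium, and elsewhere the answer is their convergent power series. A restriction of this second kind is to be expected: the integral in the half-line formula \eqref{eq:half} is singular at $\omega=-1/2$, while $f_T$ is not.

The proof has three parts. First we use the preservation of stability by symmetric exclusion, due to Borcea, Br\"and\'en and Liggett \cite{BBL}, to reduce the problem to small data. Then the exponential martingales and the superexponential estimate of \cite{KOV,BLM} express the limit through the energy of the optimal path. Finally we compute this energy. As in \cite{TKL,DG2,Can,McC} we regard the optimal path as a classical spin chain, with the Lax pair of \cite{Tak}, and we treat the boundaries by reflection (cf.\ \cite{Skl,SSJS,McC}). On a segment there are no scattering data with a linear time evolution. The new step is to replace them by the Wronskians of special solutions attached to the steps of the data. These satisfy a Pl\"ucker relation, and each has no zeros in a strip determined by the slopes of the lines that join two steps. The passage from Pl\"ucker relations to integral equations follows an idea used for Hitchin systems in \cite{GMN,AMSV}.

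\section{Exclusion between two reservoirs}\label{sec:model}

Let $\Lambda_N=\{1,\dots,N-1\}$ and $\rho_\pm\in(0,1)$. The process $\eta_t\in\{0,1\}^{\Lambda_N}$ has generator $N^2(L_{\rm exc}+L_b)$. The operator $L_{\rm exc}$ exchanges $\eta(x)$ and $\eta(x+1)$ at rate one. The operator $L_b$ fills the site $1$ at rate $\rho_-$ and empties it at rate $1-\rho_-$, and does the same at $N-1$ with $\rho_+$. For $0\le x\le N-1$ let $Q(t,x)$ be the net number of jumps from $x$ to $x+1$ up to time $t$, where $0$ and $N$ stand for the reservoirs.

Fix $0=a_0<a_1<\dots<a_M=1$ and let $d=\min_i(a_i-a_{i-1})$. Put $x_i=[Na_i]$ for $i<M$ and $x_M=N-1$. The initial law is the product measure with density $\rho_i\in(0,1)$ on $x_{i-1}<x\le x_i$, for $1\le i\le M$. We study
\[
 Z_N=\bE\exp\Big\{\sum_{i=0}^M\lambda_i\,Q(T,x_i)\Big\}.
\]
Using the same points for steps and for currents is no restriction, since the $\rho_i$ may coincide and the $\lambda_i$ may vanish. Write $\lambda_0,\dots,\lambda_M$ as the successive increments of a sequence $h_-,h_1,\dots,h_M,h_+$. If $h_x$ denotes the value $h_i$ attached to the site $x$, conservation of mass gives
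\begin{equation}\label{eq:obs}
 \sum_i\lambda_iQ(T,x_i)=\sum_{x\in\Lambda_N}h_x\big(\eta_T(x)-\eta_0(x)\big)-h_-Q(T,0)+h_+Q(T,N-1).
\end{equation}

To a pair $(\rho,h)$ we associate the rank one projection
\begin{equation}\label{eq:P1}
 P=\begin{pmatrix}1-\rho\\ \rho e^{-h}\end{pmatrix}\begin{pmatrix}1&e^{h}\end{pmatrix}.
\end{equation}
This defines $P_-,P_1,\dots,P_M,P_+$. Let $P_{(x)}$ be the projection attached to the site $x$, and let $\Pi_x$ exchange the factors $x$ and $x+1$ of $(\bC^2)^{\otimes\Lambda_N}$. By \eqref{eq:obs} and the forward Kolmogorov equation,
\begin{equation}\label{eq:trace}
 Z_N=\tr\Big(e^{TN^2\cA}\bigotimes_xP_{(x)}\Big),\qquad
 \cA=\sum_{x=1}^{N-2}(\Pi_x-1)+(P_--1)_1+(P_+-1)_{N-1}.
\end{equation}
This is invariant under a common conjugation of the projections. Conjugation by $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ turns \eqref{eq:P1} into
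\begin{equation}\label{eq:P2}
 P=\frac1{1+zq}\begin{pmatrix}1\\ z\end{pmatrix}\begin{pmatrix}1&q\end{pmatrix}
 =W\begin{pmatrix}1&0\\0&0\end{pmatrix}W^{-1},\qquad
 W=\begin{pmatrix}1&-q\\ z&1\end{pmatrix},
\end{equation}
where
\[
 z=\frac{1-\rho-\rho e^{-h}}{1-\rho+\rho e^{-h}},\qquad q=\frac{1-e^h}{1+e^h}.
\]
The map $(\rho,h)\mapsto(z,q)$ is a bijection of $(0,1)\times\bR$ onto $(-1,1)^2$. Let $\p$ be the vector of all the $2M+4$ coordinates $z,q$, and $|\p|$ its maximum norm. By \eqref{eq:trace} and \eqref{eq:P2}, $Z_N$ is holomorphic on the complex polydisc $\bD=\{|\p|<1\}$, and $Z_N(0)=1$. The physical parameters are exactly the real points of $\bD$.

\section{The generating function}\label{sec:gen}

We unfold the segment. Extend the points $a_i$ to $i\in\bZ$ by $a_{-i}=-a_i$ and $a_{i+2M}=a_i+2$, and let $I_i=(a_{i-1},a_i)$. With $R_\pm=2P_\pm-1$, extend $P_1,\dots,P_M$ to $i\in\bZ$ by
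\[
 P_{1-i}=R_-P_iR_-,\qquad P_{2M+1-i}=R_+P_iR_+ .
\]
Then $P_{i+2M}=RP_iR^{-1}$, where $R=R_+R_-$ has determinant one.

For small $\p$ the numbers $\tr P_iP_{i+1}$ are close to $1$. We can therefore write $P_i=u_iv_i$, with columns $u_i$ and rows $v_i$ such that
\begin{equation}\label{eq:norm}
 v_iu_i=v_{i+1}u_i=1,\qquad i\in\bZ .
\end{equation}
These are unique up to $(u_i,v_i)\mapsto(su_i,s^{-1}v_i)$ with one scalar $s$. In particular
\begin{equation}\label{eq:per}
 u_{i+2M}=cRu_i,\qquad v_{i+2M}=c^{-1}v_iR^{-1},\qquad c=1+O(|\p|).
\end{equation}

Let $A_i=\det(u_i,u_{i+1})$ and $B_j=\det(v_j,v_{j+1})$. For $\ga=(i,j)\in\bZ^2$ define
\[
 \omega_\ga=-A_iB_j,\qquad \ell_\ga=a_j-a_i .
\]
We think of $\ga$ as the segment from $(a_i,0)$ to $(a_j,T)$. By \eqref{eq:per}, $\omega_\ga$ and $\ell_\ga$ are \emph{periodic}, that is, invariant under $\ga\mapsto\ga+(2M,2M)$. Moreover $|\omega_\ga|\le C|\p|^2e^{|\ell_\ga|}$ and $\omega_{ii}=\tr P_iP_{i+1}-1$. We write $\sum'_\ga$ for the sum over one period, $0\le i<2M$, $j\in\bZ$.

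The intersection number of $\ga=(k,l)$ and $\ga'=(i,j)$ is
\[
 \langle\ga,\ga'\rangle=\sgn(l-j)-\sgn(k-i),\qquad \sgn 0=0 .
\]
If it is not zero, the two segments meet and $|\ell_\ga-\ell_{\ga'}|\ge d$. For $0<\delta\le d/2$ let $\Gamma_\ga$ be the line $\re\ze=\ell_\ga-\delta$ oriented upwards, and put
\[
 (\cK f)_\ga(\ze)=\sum_{\ga'\in\bZ^2}\langle\ga,\ga'\rangle\int_{\Gamma_{\ga'}}\frac{\ze\,f_{\ga'}(\ze')}{\ze'(\ze'-\ze)}\dzp ,\qquad \ze\in\Gamma_\ga .
\]
The integral equations are
\begin{equation}\label{eq:Y}
 Y_\ga(\ze)=\omega_\ga\exp\Big\{\frac{\ze^2-2\ell_\ga\ze}{4T}+\psi_\ga(\ze)\Big\},\qquad \psi=\cK\log(1+Y).
\end{equation}
Given a solution, we write $L_\ga=\log(1+Y_\ga)$ and define
\begin{equation}\label{eq:F}
 \cF_T=\frac12\psum_\ga\int_{\Gamma_\ga}\Big(1-\frac{\ell_\ga}\ze\Big)L_\ga(\ze)\dz,\qquad
 \cE_T=\frac1{4T}\psum_\ga\int_{\Gamma_\ga}L_\ga(\ze)\dz .
\end{equation}
Unless we say otherwise, $\delta=\frac d2\min(1,\sqrt T)$. We will see that near $\p=0$ the functions \eqref{eq:F} do not depend on $\delta$.

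\begin{prop}\label{prop:fix}
For every $T_0$ there is $\ve_0\in(0,1)$ such that the following holds for $T\le T_0$ and $|\p|<\ve_0$. The system \eqref{eq:Y} has a unique continuous periodic solution with $|\psi_\ga|\le1+|\ell_\ga|$. It is holomorphic in $\p$, and $|\cF_T|\le C\sqrt T$. If $\cF_T^{(n)}$ is computed from the $n$-th iterate of \eqref{eq:Y} started at $\psi=0$, then $\cF_T-\cF^{(n)}_T=O(|\p|^{2n+4})$.

The same holds for a fixed $\delta$ and $T$ in a compact subset of $(0,\infty)$. In that case the solution is differentiable in $T$.
\end{prop}

\begin{proof}
Use the norm $\sup_{\ga,\ze}|\psi_\ga(\ze)|/(1+|\ell_\ga|)$. On $\Gamma_\ga$ we have $\re(\ze^2-2\ell_\ga\ze)=\delta^2-\ell_\ga^2-(\im\ze)^2$. Hence on the unit ball
\[
 |Y_\ga(\ze)|\le C|\p|^2\exp\Big\{2|\ell_\ga|-\frac{\ell_\ga^2+(\im\ze)^2}{4T}\Big\}\le\frac12 ,
\]
and $\int|L_\ga||d\ze|\le C|\p|^2\sqrt T\,e^{2|\ell_\ga|-\ell_\ga^2/4T}$.

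The kernel of $\cK$ is $(\ze'-\ze)^{-1}-\ze'^{-1}$, so it is bounded by $2/\delta\le C/\sqrt T$. At most $C(1+|\ell_\ga|+|\ell_{\ga'}|)$ periodic translates of $\ga'$ meet $\ga$. It follows that the map $\psi\mapsto\cK\log(1+Y)$ has norm and Lipschitz constant at most $C|\p|^2$ on the unit ball. This map is holomorphic in $(\psi,\p)$, and smooth in $T$ when $\delta$ is fixed. The contraction principle and the bound $|1-\ell_\ga/\ze|\le3$ give all the statements.
\end{proof}

\begin{prop}\label{prop:der}
For fixed $\delta$ we have $\partial_T\cF_T=\cE_T$.
\end{prop}

\begin{proof}
Let $w=Y/(1+Y)$ and $(f,g)=\sum'_\ga\int_{\Gamma_\ga}f_\ga g_\ga w_\ga\,\ze^{-2}\dz$. The expression $\langle\ga,\ga'\rangle/(\ze\ze'(\ze'-\ze))$ is symmetric under $(\ga,\ze)\leftrightarrow(\ga',\ze')$. So $f\mapsto\cK(wf)$ is symmetric for this bilinear form, on periodic families of polynomial growth. Put
\[
 f^0=\frac{\ze^2-\ell_\ga\ze}{2T},\quad f=f^0+\ze\partial_\ze\psi,\qquad
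 g^0=-\frac{\ze^2-2\ell_\ga\ze}{4T^2},\quad g=g^0+\partial_T\psi ,
\]
so that $\ze\partial_\ze L=wf$ and $\partial_TL=wg$. Differentiating \eqref{eq:Y} gives $g=g^0+\cK(wg)$. The kernel of $\cK$ is homogeneous of degree $-1$, so an integration by parts shows that $\cK$ commutes with $\ze\partial_\ze$. Thus $f=f^0+\cK(wf)$, and by symmetry $(f^0,g)=(f,g^0)$. We conclude that
\[
 \partial_T\cF_T=T(f^0,g)=T(f,g^0)=-\frac1{4T}\psum_\ga\int_{\Gamma_\ga}(\ze-2\ell_\ga)\,\partial_\ze L_\ga\dz=\cE_T .\qedhere
\]
\end{proof}

\section{The large deviation theorem}\label{sec:thm}

\begin{thm}\label{thm:main}
Fix $T>0$ and the points $a_0,\dots,a_M$.
\begin{enumerate}
\item The functions $N^{-1}\log Z_N$ converge locally uniformly on $\bD$ to a holomorphic function $F_T$.
\item For $|\p|<\ve_0$ we have $F_T=\cF_T$, as defined by \eqref{eq:Y} and \eqref{eq:F}. On the whole of $\bD$, and so for all densities in $(0,1)$ and all real $\lambda_i$, $F_T$ is the limit as $n\to\infty$ of the Taylor polynomial of degree $2n+3$ of $\cF_T^{(n)}$.
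\item Let $J_N=(N^{-1}Q(T,x_i))_{0\le i\le M}$ and $I_T(J)=\sup_\lambda\{\lambda\cdot J-F_T\}$. For closed $\mathcal C$ and open $\mathcal O$ in $\bR^{M+1}$,
\begin{align*}
 \limsup_{N\to\infty}\frac1N\log\bP(J_N\in\mathcal C)&\le-\inf_{\mathcal C}I_T,\\
 \liminf_{N\to\infty}\frac1N\log\bP(J_N\in\mathcal O)&\ge-\inf_{\mathcal O}I_T .
\end{align*}
\end{enumerate}
\end{thm}

In particular $F_T$ is real analytic in the densities and the counting fields. All joint cumulants of the currents, divided by $N$, converge to its derivatives.

\begin{cor}
Let $M=1$, $\rho_1=\rho_+$, $\lambda_0=\lambda$ and $\lambda_1=0$. Then $F_T=f_T(\omega)$, where $f_T$ is holomorphic in $\bC\setminus(-\infty,-1]$ and is given near $0$ by \eqref{eq:f} and \eqref{eq:Yn}.
\end{cor}

\begin{proof}
Here $P_2=P_1=P_+$, so $A_i=B_i=0$ for odd $i$. Write $P_+=uv$ and take $u_0=R_-u$. Then \eqref{eq:norm} gives $u_1=u_2=cu$ with $c=vR_-u=1+2\omega$, and this is the constant in \eqref{eq:per}. Hence $\omega_{0,2n}=(c^2-1)c^{-2n}$. The intersection numbers of $(0,2n)$ with the translates of $(0,2m)$ add up to $2(n-m)$. This gives \eqref{eq:f} and \eqref{eq:Yn}.

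Now take $z_\pm=q_\pm=\mp s$ with $|s|<1$. Then $\omega=4w/(1-w)^2$ with $w=-s^2$. By the theorem, $f_T$ is holomorphic in the disc $|w|<1$, which is mapped conformally onto $\bC\setminus(-\infty,-1]$. The identity $F_T=f_T(\omega)$ extends to all real parameters by analyticity.
\end{proof}

We compare with the two known regimes. As $T\to0$ only $Y_0$ survives, and for small $\omega$
\begin{equation}\label{eq:half}
 \frac{f_T(\omega)}{\sqrt T}\longrightarrow\frac1{2\pi}\int_\bR\log\big(1+4\omega(1+\omega)e^{-k^2}\big)\,dk .
\end{equation}
This is the half-line formula of \cite{GMMSB,SSJS}. Next let $p_T(y)=(4\pi T)^{-1/2}e^{-y^2/4T}$. One iteration of \eqref{eq:Yn} gives $\partial_Tf_T=e_1\omega+e_2\omega^2+O(\omega^3)$, with $e_1=2\sum_np_T(2n)$ and
\begin{align*}
 e_2={}&e_1-4\sum_np_{2T}(4n)+16e_1\sum_{m\ge1}m\int_{2m}^\infty p_T(s)\,ds\\
 &-32\sum_{n>m}(n-m)\int_0^\infty p_T(2n+s)\,p_T(2m-s)\,ds .
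\end{align*}
As $T\to\infty$, the Euler--Maclaurin formula shows that the four terms are $1$, $-1$, $2T-\frac23$ and $-2T+\frac13$, up to $o(1)$. So $e_1\to1$ and $e_2\to-\frac13$, the first two coefficients of $\log^2(\sqrt{1+\omega}+\sqrt\omega)$.

\section{The zero-free estimate}\label{sec:zero}

The first statement below rests on the preservation of stability found in \cite{BBL}. We include the argument in the form that we need.

\begin{prop}\label{prop:zero}
$Z_N$ has no zeros in $\bD$. On compact subsets of $\bD$ we have $|Z_N|\le e^{CN}$.
\end{prop}

\begin{proof}
Call $\Xi\in(\bC^2)^{\otimes\Lambda_N}$ \emph{stable} if the polynomial $\big(\bigotimes_x(1,w_x)\big)\Xi$ does not vanish when all $|w_x|<1$. The vector $\bigotimes_x(1,z_x)^{\mathsf t}$ is stable. So it is enough to show that $e^{t\cA}$ preserves stability. By the Trotter formula, Hurwitz's theorem and the invertibility of $e^{t\cA}$, we may treat each term of $\cA$ separately.

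A boundary term gives $\theta+(1-\theta)P$ with $\theta\in(0,1]$, and
\[
 (1,w)\big(\theta+(1-\theta)P\big)=(1+wz)\Big[\theta\frac{(1,w)}{1+wz}+(1-\theta)\frac{(1,q)}{1+qz}\Big].
\]
The rows $(1,w)/(1+wz)$ with $|w|<1$ form a convex set, because they depend affinely on $w/(1+wz)$, which ranges over a disc. So the right hand side is a nonzero multiple of some $(1,w')$ with $|w'|<1$.

A bulk term gives $\theta+(1-\theta)\Pi_x$. Fix the other variables and write the polynomial as $f=a+bw_1+cw_2+ew_1w_2$. We must show that $\theta f(w_1,w_2)+(1-\theta)f(w_2,w_1)\ne0$, and we may assume $w_1\ne w_2$. Apply one automorphism of the disc to both variables, clear denominators, and dilate. This reduces us to $(w_1,w_2)=(1,-1)$, with $f$ free of zeros on the closed bidisc. Then $|c+ew|<|a+bw|$ for $|w|=1$, that is,
\[
 2|a\bar b-c\bar e|<|a|^2+|b|^2-|c|^2-|e|^2 .
\]
Adding the same inequality with $b$ and $c$ exchanged, we get
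\[
 |a(\bar b-\bar c)+(b-c)\bar e|<|a|^2-|e|^2 .
\]
Our combination equals $a-e+(2\theta-1)(b-c)$. If it vanished, then $b-c=\tau(a-e)$ with $\tau$ real and $|\tau|\ge1$. The left hand side of the last inequality would be $|\tau|(|a|^2-|e|^2)$, a contradiction.

For the bound, let $(z,q)$ vary linearly from $(z_-,q_-)$ at $x=1$ to $(z_+,q_+)$ at $x=N-1$, and let $W_x$ be the corresponding matrices in \eqref{eq:P2}. Conjugate $\cA$ by $\bigotimes_xW_x$, which costs a factor $e^{CN}$. The boundary terms become $-\diag(0,1)\le0$. The exchange $\Pi_x$ becomes
\[
 \tilde\Pi_x=\Pi_x\big(1+N^{-1}(X\otimes1-1\otimes X)+O(N^{-2})\big)
\]
with $X$ bounded. The first order term anticommutes with $\Pi_x$. If $\Xi$ is a unit vector and $\Xi_a=\frac12(1-\Pi_x)\Xi$, it follows that
\[
 \re\langle\Xi,(\tilde\Pi_x-1)\Xi\rangle\le-2\|\Xi_a\|^2+CN^{-1}\|\Xi_a\|+CN^{-2}\le C'N^{-2}.
\]
So the conjugate of $e^{TN^2\cA}$ has norm at most $e^{C'TN}$.
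\end{proof}

\section{The optimal path}\label{sec:path}

Let $\phi(\rho)=\rho(1-\rho)$. The Hamilton equations of the Macroscopic Fluctuation Theory are
\begin{equation}\label{eq:MFT}
 \rho_t=\rho_{yy}-2(\phi(\rho)H_y)_y,\qquad H_t=-H_{yy}-\phi'(\rho)H_y^2,
\end{equation}
where the subscripts $t$ and $y$ denote derivatives. Let $P(y,t)$ be the projection associated with $(\rho,H)$, and $(z,q)$ its coordinates. A direct computation shows that \eqref{eq:MFT} is equivalent to the Landau--Lifshitz equation
\begin{equation}\label{eq:LL}
 P_t=[P_{yy},P],
\end{equation}
and that this in turn is equivalent to
\begin{equation}\label{eq:zq}
 z_t=z_{yy}-\frac{2qz_y^2}{1+zq},\qquad -q_t=q_{yy}-\frac{2zq_y^2}{1+zq}.
\end{equation}
The last two forms make sense for complex fields. We impose
\begin{equation}\label{eq:bc}
 z(\cdot,0)=z^0,\qquad q(\cdot,T)=q^0,\qquad P(0,t)=P_-,\qquad P(1,t)=P_+ .
\end{equation}
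The \emph{data} $z^0,q^0$ are complex functions of bounded variation on $[0,1]$, equal to $z_\pm,q_\pm$ at the endpoints. Their \emph{size} $\ve$ is the sum of their suprema and total variations. The vector $\p$ defines step data of size at most $C|\p|$. Let $m(t)=\min(t,T-t)$. The next proposition uses standard parabolic estimates and is proved in Appendix A.

\begin{prop}\label{prop:pde}
For every $T_0$ there is $\ve_1>0$ such that, for $T\le T_0$ and $\ve<\ve_1$, the problem \eqref{eq:zq}, \eqref{eq:bc} has a solution with the following properties.
\begin{enumerate}
\item It is classical on $[0,1]\times(0,T)$ and has limits in $L^1$ at $t=0$ and $t=T$. It is holomorphic in the data, and real for real data.
\item $|z|+|q|+\|z_y\|_{L^1}+\|q_y\|_{L^1}+m^{1/2}(|z_y|+|q_y|)+m(|z_t|+|q_t|)\le C\ve$.
\item If data of size less than $\ve_1$ converge in $L^1$, with fixed endpoint values, then the solutions at time $T/2$ converge in $C^1$.
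\item If the data are smooth and constant near the endpoints, the solution is $C^{2,1}$ on $[0,1]\times[0,T]$, and $z_y,q_y$ are bounded uniformly in $T\le T_0$. As a function of $(y,t/T)$ it is continuous in $T$ for the $C^{2,1}$ norm. Moreover $q(\cdot,0)\to q^0$ uniformly as $T\to0$.
\end{enumerate}
\end{prop}

The \emph{energy} of the solution with time horizon $T$ is
\begin{equation}\label{eq:E}
 E_T=\int_0^1\big(\phi(\rho)H_y^2-\rho_yH_y\big)dy=-\frac12\int_0^1\tr P_y^2\,dy=-\int_0^1\frac{z_yq_y}{(1+zq)^2}\,dy .
\end{equation}
It does not depend on $t$, because $P_t=0$ at the endpoints and $\tr(P_{yy}[P_{yy},P])=0$. Evaluating it at $t=T/2$ gives
\begin{equation}\label{eq:Ebound}
 |E_T|\le C\ve^2T^{-1/2}.
\end{equation}

\section{The exponential martingale}\label{sec:mart}

\begin{prop}\label{prop:lim}
For $\p$ real and small, $\displaystyle\lim_{N\to\infty}N^{-1}\log Z_N=\int_0^TE_s\,ds$.
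\end{prop}

We first prove the same formula for small real data that are smooth and constant near the endpoints. Such data correspond to smooth profiles $\rho^0(y)$ and $h(y)$. We define $Z_N$ by the right hand side of \eqref{eq:obs}, with $h_x=h(x/N)$ and initial density $\rho^0(x/N)$.

\subsection{The change of measure}
Let $(\rho,H)$ be the solution given by Proposition \ref{prop:pde}. The conditions \eqref{eq:bc} say that $(\rho,H)=(\rho_\pm,h_\pm)$ at the endpoints, that $H(\cdot,T)=h$, and that
\begin{equation}\label{eq:init}
 \rho(\cdot,0)=\frac{\rho^0e^{H(\cdot,0)-h}}{1-\rho^0+\rho^0e^{H(\cdot,0)-h}} .
\end{equation}
Put $D_x=H(\frac{x+1}N,t)-H(\frac xN,t)$, and use the convention $\eta(0)=\rho_-$, $\eta(N)=\rho_+$. The exponential of
\begin{align*}
 \sum_{x=0}^{N-1}\int_0^T\Big\{D_x\,dQ(t,x)&-N^2\eta_t(x)(1-\eta_t(x+1))(e^{D_x}-1)\,dt\\
 &-N^2\eta_t(x+1)(1-\eta_t(x))(e^{-D_x}-1)\,dt\Big\}
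\end{align*}
is the final value of a mean one martingale. It is the density of the weakly asymmetric dynamics whose rates are multiplied by $e^{\pm D_x}$. Comparing with the martingale of $2H$, we see that its second moment is at most $e^{CN}$. Let $\bP^H$ be the law of this dynamics started from the product measure with profile \eqref{eq:init}.

We sum by parts and expand the exponentials. The observable \eqref{eq:obs} then equals the logarithm of the martingale plus
\begin{align*}
 &\sum_x\big(H(\tfrac xN,0)-h(\tfrac xN)\big)\eta_0(x)+N\int_0^T\big(\rho_-H_y(0,t)-\rho_+H_y(1,t)\big)dt\\
 &\quad+\int_0^T\sum_x\Big[(H_t+H_{yy})\,\eta_t(x)+\tfrac12H_y^2\big(\eta_t(x)-\eta_t(x+1)\big)^2\Big]dt+o(N),
\end{align*}
uniformly over trajectories. Let $\bar\eta_t(x)=\eta_t(x)-\rho(\frac xN,t)$. Up to $O(1/N)$,
\[
 \tfrac12\big(\eta(x)-\eta(x+1)\big)^2=\phi(\rho)+\tfrac12\phi'(\rho)\big(\bar\eta(x)+\bar\eta(x+1)\big)-\bar\eta(x)\bar\eta(x+1).
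\]
By the second equation in \eqref{eq:MFT}, the terms linear in $\bar\eta$ cancel up to $o(N)$. We obtain
\begin{equation}\label{eq:tilt}
 Z_N=e^{NS_T+o(N)}\,\bE^H\big(e^{-V_N}\big),\qquad
 V_N=\int_0^T\sum_xH_y(\tfrac xN,t)^2\,\bar\eta_t(x)\bar\eta_t(x+1)\,dt,
\end{equation}
where
\begin{equation}\label{eq:S}
\begin{split}
 S_T={}&\int_0^1\log\big(1-\rho^0+\rho^0e^{H(\cdot,0)-h}\big)dy\\
 &+\int_0^T\Big[\rho_-H_y(0,t)-\rho_+H_y(1,t)+\int_0^1\rho^2H_y^2\,dy\Big]dt .
\end{split}
\end{equation}

\subsection{The upper and lower bounds}
Let $\eta^\theta(x)$ be the average of $\eta$ over the sites within distance $\theta N$ of $x$. We use the superexponential estimate \cite[Theorem 3.2]{BLM}: for every continuous $G$, every $b>0$ and arbitrary initial configurations,
\[
 \lim_{\theta\to0}\limsup_{N\to\infty}\frac1N\log\bP\Big(\Big|\int_0^T\sum_xG(\tfrac xN,t)\big[\eta_t(x)\eta_t(x+1)-\eta_t^\theta(x)^2\big]dt\Big|>bN\Big)=-\infty .
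\]
The sum is over the sites at distance more than $\theta N$ from the boundary. By the Schwarz inequality the estimate also holds for $\bP^H$. So, outside a superexponentially small event, $V_N/N$ is arbitrarily close to
\begin{equation}\label{eq:sq}
 \frac1N\int_0^T\sum_xH_y(\tfrac xN,t)^2\big(\eta^\theta_t(x)-\rho(\tfrac xN,t)\big)^2dt\ \ge\ 0 .
\end{equation}
Since $|V_N|\le CN$, \eqref{eq:tilt} gives $\limsup N^{-1}\log Z_N\le S_T$.

Under $\bP^H$ the empirical density converges to $\rho$. This is the hydrodynamic limit of weakly asymmetric exclusion \cite{KOV,BLM}. Indeed, by the same replacement every limit point is a bounded weak solution of the first equation in \eqref{eq:MFT}, with the same initial and boundary values as $\rho$. Such a solution is unique by Duhamel's formula and Gronwall's inequality. Thus \eqref{eq:sq} tends to zero as $N\to\infty$ and then $\theta\to0$, and $\bE^HV_N=o(N)$. Jensen's inequality gives $\liminf N^{-1}\log Z_N\ge S_T$.

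\subsection{Proof of Proposition \ref{prop:lim}}
We show that $S_T=\int_0^TE_s\,ds$. Let $\mathcal H$ be the relative entropy of Bernoulli laws. In the time variable $s=t/T$ consider
\begin{align*}
 \cS_T(\rho,H)={}&\int_0^1\big[\rho\,(H-h)-\mathcal H(\rho,\rho^0)\big]_{s=0}\,dy\\
 &+\int_0^1\!\!\int_0^1\big[\rho H_s+T\big(\phi(\rho)H_y^2-\rho_yH_y\big)\big]dy\,ds ,
\end{align*}
on regular pairs with $H=h$ at $s=1$ and $(\rho,H)=(\rho_\pm,h_\pm)$ at the endpoints. This functional is concave in $\rho$ and convex in $H$. By \eqref{eq:MFT} and \eqref{eq:init}, the solution $(\rho^T,H^T)$ with horizon $T$ is a critical point. It is therefore a saddle point, and its value is $S_T$. Consequently
\[
 (\cS_{T'}-\cS_T)(\rho^T,H^{T'})\le S_{T'}-S_T\le(\cS_{T'}-\cS_T)(\rho^{T'},H^T).
\]
By Proposition \ref{prop:pde}(4) we get $\partial_TS_T=E_T$. The same statement and \eqref{eq:S} give $S_T\to0$ as $T\to0$. This proves the formula for smooth data.

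Now smooth the step data on $M+1$ intervals of total length $1/n$, without increasing their size. In the basis of \eqref{eq:P1} the matrix $e^{TN^2\cA}$ has nonnegative entries, and the entries of the $P_{(x)}$ are bounded above and below by positive constants. By \eqref{eq:trace}, the smoothing changes $\log Z_N$ by at most $C(N/n+1)$. By Proposition \ref{prop:pde}(3), \eqref{eq:Ebound} and dominated convergence, $\int_0^TE_s\,ds$ converges to its value for the step data as $n\to\infty$. \qed

\section{The Wronskians}\label{sec:wr}

It remains to compute $E_T$ for step data. In this section and the next one $T$ is fixed, constants may depend on it, and $\p$ is complex with $\ve=|\p|$ small.

Extend $P$ and the frame $W$ of \eqref{eq:P2} to $y\in\bR$ by
\begin{gather*}
 P(-y)=R_-P(y)R_-,\qquad P(2-y)=R_+P(y)R_+,\\
 W(-y)=R_-W(y)\sigma,\qquad W(2-y)=R_+W(y)\sigma,
\end{gather*}
where $\sigma=\diag(1,-1)$. Both extensions are continuous, $P=W\diag(1,0)W^{-1}$, and $W(y+2)=RW(y)$. Since $P_y$ anticommutes with $2P-1$, it is continuous across the integers. Hence $\mathsf J=[P_y,P]$ is continuous, and $P_t=\mathsf J_y$ by \eqref{eq:LL}. The matrix $W^{-1}\mathsf JW$ has zero diagonal. By Proposition \ref{prop:pde}(2), uniformly in $y\in\bR$,
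\begin{equation}\label{eq:Wb}
 |W^{-1}W_y|+|W^{-1}\mathsf JW|\le C\ve\,m(t)^{-1/2},\qquad |W^{-1}W_t|\le C\ve\,m(t)^{-1}.
\end{equation}
Also $W(y,t)^{-1}W(y',t')=1+O(\ve)$ when $|y-y'|$ is bounded.

For $\ka\in\bC$ consider the linear system
\begin{equation}\label{eq:lax}
 s_y=\ka Ps,\qquad s_t=(-\ka^2P+\ka\mathsf J)s .
\end{equation}
It is compatible because $P_t=\mathsf J_y$ and $[P,\mathsf J]=-P_y$. Its coefficients are integrable in time, so its solutions extend continuously to $t=0$ and $t=T$, where they still satisfy the first equation. The determinant of two solutions is a constant multiple of $e^{\ka y-\ka^2t}$. We write $\ze=2T\ka$ throughout.

By \eqref{eq:bc}, $P(y,0)u_i=u_i$ on $I_i$ and $v_jP(y,T)=v_j$ on $I_j$. So there are solutions $s_i$ of \eqref{eq:lax}, and row solutions $r_j$ of the adjoint system, such that
\[
 s_i(y,0)=e^{\ka y}u_i\quad(y\in I_i),\qquad r_j(y,T)=e^{-\ka y+\ka^2T}v_j\quad(y\in I_j).
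\]
The products
\[
 G_{ij}(\ze)=r_js_i
\]
do not depend on $(y,t)$. They are entire in $\ze$, holomorphic in $\p$, and periodic by \eqref{eq:per}. They equal $1$ when $\p=0$, and $G_{ij}(0)=v_ju_i$.

We evaluate $\det(s_i,s_{i+1})$ at $(a_i,0)$ and transport it to $(a_j,T)$, where $\det(r_j,r_{j+1})$ is known. The product of the two determinants gives the Pl\"ucker relation
\begin{equation}\label{eq:pl}
 G_{i+1,j}G_{i,j+1}-G_{ij}G_{i+1,j+1}=\omega_{ij}\exp\frac{\ze^2-2\ell_{ij}\ze}{4T}.
\end{equation}

Let $b_i$ be the midpoint of $I_i$.

\begin{prop}\label{prop:wkb}
If $\p$ is small enough then, for all $i,j\in\bZ$, $G_{ij}$ has no zeros in the strip $|\re\ze-(b_j-b_i)|<3$. The logarithm $g_{ij}$ that vanishes at $\p=0$ satisfies there
\begin{equation}\label{eq:gb}
 |g_{ij}(\ze)|\le C|\p|\,\big(|i-j|+\log(2+|\ze|)\big).
\end{equation}
\end{prop}

\begin{proof}
We integrate \eqref{eq:lax} along the line $y(t)=b_i+\nu t$, with $\nu=(b_j-b_i)/T$. Put $K=1+|\ka|$ and
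\[
 \mu=\nu\ka-\ka^2=|\ka|^2+(\nu-2\re\ka)\ka .
\]
In the strip we have $|\nu-2\re\ka|<3/T$. Hence
\[
 |\nu|\le CK,\qquad|\mu|\le CK^2,\qquad\re\mu\ge K^2/2-C,
\]
with constants independent of $i$ and $j$. The vector $\hat s(t)=e^{-\ka y(t)+\ka^2t}s_i(y(t),t)$ satisfies
\[
 \hat s'=\big(-\mu(1-P)+\ka\mathsf J\big)\hat s,\qquad \hat s(0)=u_i,\qquad G_{ij}=v_j\hat s(T).
\]

Let $W_k=W(b_k,T/2)$. There are scalars $n_k,n_k'$ such that $W_k^{-1}u_k=n_k(1,O(\ve))^{\mathsf t}$ and $v_kW_k=n'_k(1,O(\ve))$. By \eqref{eq:norm}, $n_kn'_k$ and $n_kn'_{k+1}$ are $1+O(\ve)$. Therefore $\big|\log|n_in'_j|\big|\le C\ve(1+|i-j|)$.

Let $\tau=\min(T/2,K^{-2})$ and $\chi(t)=W(y(t),t)^{-1}\hat s(t)$. On $[0,\tau]$ the line moves a bounded distance. In the constant frame $W_i$ the coefficient of the equation is $-\mu\diag(0,1)+O(\ve K^2+\ve Kt^{-1/2})$. The error has integral $O(\ve)$, and $|\mu|\tau\le C$. Thus $\chi(\tau)=n_i(1+O(\ve),O(\ve))^{\mathsf t}$.

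On $[\tau,T-\tau]$ we have
\[
 \chi'=\big(-\mu\diag(0,1)+\ka W^{-1}\mathsf JW-W^{-1}(W_t+\nu W_y)\big)\chi ,
\]
and $m^{-1/2}\le CK$. By \eqref{eq:Wb}, the last two terms are $O(\ve Km^{-1/2})$, and their diagonal is $O(\ve|\nu|m^{-1/2}+\ve m^{-1})$. As long as $\varrho=\chi_2/\chi_1$ has modulus at most $1$, it satisfies $\varrho'=-\mu\varrho+O(\ve Km^{-1/2})$. Since $m(t)/m(s)\le1+CK^2|t-s|$ on this interval,
\[
 |\varrho(t)|\le C\ve e^{-K^2(t-\tau)/2}+C\ve\int_\tau^te^{-K^2(t-s)/2}\frac{K\,ds}{m(s)^{1/2}}\le\frac{C\ve}{Km(t)^{1/2}}\le C\ve .
\]
For small $\ve$ this bound therefore persists up to $T-\tau$. It follows that $\chi_1$ does not vanish and that
\[
 |(\log\chi_1)'|\le C\ve\big(|\nu|m^{-1/2}+m^{-1}\big).
\]
The integral of the right hand side is at most $C\ve(|i-j|+\log 2K)$.

The interval $[T-\tau,T]$ is treated like $[0,\tau]$, in the frame $W_j$. It gives $G_{ij}=n'_j\chi_1(T-\tau)(1+O(\ve))$. So $G_{ij}\ne0$, and $\re g_{ij}$ satisfies \eqref{eq:gb}. The Borel--Carath\'eodory inequality in $\p$ gives the same bound for $g_{ij}$ on a smaller ball.
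\end{proof}

For $\ga=(i,j)$ and $|\re\ze-\ell_\ga|\le1$, the proposition applies to all four functions in \eqref{eq:pl}. In this strip we now \emph{define}
\begin{equation}\label{eq:Ydef}
 \psi_\ga=-g_{ij}-g_{i+1,j+1},\qquad Y_\ga=\omega_\ga\exp\Big\{\frac{\ze^2-2\ell_\ga\ze}{4T}+\psi_\ga\Big\},\qquad L_\ga=\log(1+Y_\ga).
\end{equation}
By \eqref{eq:gb},
\begin{equation}\label{eq:Yb}
 |Y_\ga(\ze)|\le C|\p|^2\exp\Big\{-\frac{\ell_\ga^2+(\im\ze)^2}{8T}\Big\}\le\frac12 .
\end{equation}
Taking the logarithms that vanish at $\p=0$, we can write \eqref{eq:pl} as
\begin{equation}\label{eq:log}
 g_{i+1,j}+g_{i,j+1}-g_{ij}-g_{i+1,j+1}=L_{ij}.
\end{equation}

\section{The integral equations}\label{sec:rh}

\subsection{The Riemann--Hilbert problem}

\begin{prop}\label{prop:rh}
For every $\delta\in(0,d/2]$ and small $\p$, the functions \eqref{eq:Ydef} are the solution of \eqref{eq:Y} given by Proposition \ref{prop:fix}.
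\end{prop}

\begin{proof}
Let $\ze$ lie on none of the lines $\Gamma_\ga$, and put $\xi=\re\ze+\delta$. For $y\in\bR$ consider the pair $(k,l)$ with $y\in I_k$ and $y+\xi\in I_l$. As $y$ increases, one coordinate at a time increases by one. The pair describes a staircase $\Sigma_\xi\subset\bZ^2$ that meets every row and every column. Proposition \ref{prop:wkb} applies to $g_{kl}(\ze)$ for every $(k,l)\in\Sigma_\xi$.

There is a unique array of the form $f_{kl}(\ze)=\alpha_k+\beta_l$, $(k,l)\in\bZ^2$, that agrees with $g_{kl}(\ze)$ on $\Sigma_\xi$. Indeed, each step of the staircase determines one increment of $\alpha$ or of $\beta$. For fixed $(k,l)$, $f_{kl}$ is a signed sum of $O(1+|\xi|)$ values of $g$ on the staircase. So it is holomorphic between the lines $\Gamma_\ga$ and continuous up to them. By \eqref{eq:gb},
\begin{equation}\label{eq:fb}
 |f_{kl}(\ze)|\le C_{kl}(1+|\re\ze|)^2\log(2+|\ze|).
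\end{equation}
For $\ze=0$ the staircase consists of the points $(i,i)$ and $(i,i+1)$. Hence $f_{kl}(0)=0$, by \eqref{eq:norm}.

Suppose that $\ze$ crosses one of the lines from left to right. For each $(i,j)$ such that $\Gamma_{ij}$ is this line, the staircase loses the point $(i+1,j)$ and gains $(i,j+1)$. The points $(i,j)$ and $(i+1,j+1)$ stay on it, and nothing else changes. We claim that
\begin{equation}\label{eq:jump}
 f_{kl}^{\rm right}=f_{kl}^{\rm left}+\sum_{(i,j)}\big(1_{l>j}-1_{k>i}\big)L_{ij},
\end{equation}
where the sum is over these pairs and has finitely many nonzero terms. The right hand side has the form $\alpha_k+\beta_l$, so it is enough to check the claim on the new staircase. At a point common to the two staircases every term of the sum vanishes. At a new point $(i,j+1)$ the sum is $L_{ij}$, while $f^{\rm left}_{i,j+1}=g_{ij}+g_{i+1,j+1}-g_{i+1,j}$. So the claim follows from \eqref{eq:log}.

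Define
\begin{equation}\label{eq:Phi}
 \Phi_{kl}(\ze)=\sum_{i,j\in\bZ}\big(1_{k>i}-1_{l>j}\big)\int_{\Gamma_{ij}}\Big(\frac1{\ze'-\ze}-\frac1{\ze'}\Big)L_{ij}(\ze')\dzp .
\end{equation}
Each integral is $O(e^{-\ell_{ij}^2/8T})$ uniformly in $\ze$. To see this, use \eqref{eq:Yb} and, in the first term, move the contour away from $\ze$ by $1/4$. Only $O(1+|\ell_{ij}|)$ translates of a given $(i,j)$ contribute. Thus $\Phi_{kl}$ is bounded. It vanishes at $0$, and by the Plemelj formula it has the jumps \eqref{eq:jump}.

It follows that $f_{kl}-\Phi_{kl}$ is entire. By \eqref{eq:fb} it is a polynomial with at most logarithmic growth on the imaginary axis, and hence a constant. Evaluating at $0$ we get $f_{kl}=\Phi_{kl}$.

For $\ze\in\Gamma_{kl}$ the points $(k,l)$ and $(k+1,l+1)$ belong to both adjacent staircases. Therefore $\psi_{kl}=-\Phi_{kl}-\Phi_{k+1,l+1}$ there. Since $1_{k>i}+1_{k+1>i}=1+\sgn(k-i)$, this is the equation $\psi=\cK L$. Together with \eqref{eq:Yb} it gives $|\psi_\ga|\le C|\p|^2(1+|\ell_\ga|)$. So $\psi$ lies in the uniqueness class of Proposition \ref{prop:fix}.
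\end{proof}

The functions \eqref{eq:Ydef} do not depend on $\delta$. By Cauchy's theorem, neither do $\cF_T$ and $\cE_T$ near $\p=0$.

\subsection{The energy}

\begin{prop}\label{prop:en}
For small $\p$ we have $E_T=\cE_T$.
\end{prop}

\begin{proof}
The monodromy $(\mathsf Ms)(y,t)=R^{-1}s(y+2,t)$ acts on the two dimensional space of solutions of \eqref{eq:lax}. We compute its trace in two ways, as $\ka\to\infty$ along the imaginary axis.

We first use the equation in $y$ at time $T/2$. The vector $\chi=W^{-1}s$ solves $\chi_y=(\ka\diag(1,0)-W^{-1}W_y)\chi$, and $\mathsf M$ acts on it as translation by $2$. On $[0,1]$,
\[
 W^{-1}W_y=\frac1{1+zq}\begin{pmatrix}qz_y&-q_y\\ z_y&zq_y\end{pmatrix}.
\]
This matrix has period $2$. Its diagonal is odd in $y$ and its other entries are even. A periodic diagonal change of basis removes the diagonal and leaves
\[
 \chi_y=\begin{pmatrix}\ka&V\\U&0\end{pmatrix}\chi,
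\]
with $U$ and $V$ periodic and Lipschitz. By \eqref{eq:E}, $\int_0^2UV\,dy=2E_T$.

The substitution $\chi=\big(1+\ka^{-1}\left(\begin{smallmatrix}0&-V\\U&0\end{smallmatrix}\right)\big)\tilde\chi$ turns the coefficient into $\diag(\ka+UV/\ka,-UV/\ka)$, plus an off-diagonal term $O(\ka^{-1})$, plus $O(\ka^{-2})$. The off-diagonal term contributes to the trace only at second order. Hence
\begin{equation}\label{eq:tr1}
 \tr\mathsf M=e^{2\ka}\Big(1+\frac{2E_T}\ka\Big)+1-\frac{2E_T}\ka+O(\ka^{-2}).
\end{equation}

Next we use the Wronskians. Let $s\wedge s'=e^{-\ka y+\ka^2t}\det(s,s')$, and let $\check r_j$ be the solution of \eqref{eq:lax} with $s\wedge\check r_j=r_js$ for every solution $s$. Then $s_i\wedge s_{i+1}=A_ie^{\ka a_i}$ and $\check r_j\wedge\check r_{j+1}=B_je^{T\ka^2-\ka a_j}$. Therefore
\begin{align*}
 G_{ii}\,\check r_{i+1}&=G_{i,i+1}\,\check r_i-B_ie^{T\ka^2-\ka a_i}s_i,\\
 G_{i,i+1}\,s_{i+1}&=G_{i+1,i+1}\,s_i+A_ie^{\ka a_i}\check r_{i+1}.
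\end{align*}
Write $(s_{2M},\check r_{2M})=(s_0,\check r_0)\Theta$. By periodicity $\det\Theta=1$. By \eqref{eq:gb} the functions $G$ above and their inverses grow at most polynomially, while $e^{T\ka^2}$ has Gaussian decay. So, up to $O(\ka^{-2})$, the matrix $\Theta$ is triangular with diagonal $(e^{\Delta},e^{-\Delta})$, where
\[
 \Delta=\sum_{i=0}^{2M-1}(g_{i+1,i+1}-g_{i,i+1})=f_{2M,0}-f_{0,0}.
\]
By \eqref{eq:Phi} and \eqref{eq:F},
\[
 \Delta=\psum_\ga\int_{\Gamma_\ga}\Big(\frac1{\ze'-\ze}-\frac1{\ze'}\Big)L_\ga(\ze')\dzp=\mathrm{const}-\frac{2\cE_T}\ka+O(\ka^{-2}).
\]
By \eqref{eq:per}, $\mathsf Ms_{2M}=ce^{2\ka}s_0$ and $\mathsf M\check r_{2M}=c^{-1}\check r_0$. Hence $\tr\mathsf M=ce^{2\ka}\Theta_{22}+c^{-1}\Theta_{11}$. For some constant $c'\ne0$ this gives
\begin{equation}\label{eq:tr2}
 \tr\mathsf M=c'e^{2\ka}\Big(1+\frac{2\cE_T}\ka\Big)+\frac1{c'}\Big(1-\frac{2\cE_T}\ka\Big)+O(\ka^{-2}).
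\end{equation}
Since $e^{2\ka}$ oscillates, comparing \eqref{eq:tr1} with \eqref{eq:tr2} gives first $c'=1$ and then $E_T=\cE_T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Consider one Taylor coefficient of $\cF_s$ at $\p=0$, as a function of $s\in(0,T]$. It does not depend on $\delta$. By Propositions \ref{prop:der} and \ref{prop:en}, its derivative is the corresponding coefficient of $E_s$. It tends to zero as $s\to0$, because $|\cF_s|\le C\sqrt s$ on a fixed ball. By \eqref{eq:Ebound}, $\int_0^TE_s\,ds$ is holomorphic near $\p=0$ and can be integrated term by term. Therefore
\[
 \cF_T=\int_0^TE_s\,ds
\]
near $\p=0$. By Proposition \ref{prop:lim}, $N^{-1}\log Z_N\to\cF_T$ for small real $\p$.

By Proposition \ref{prop:zero}, the functions $N^{-1}\log Z_N$ are holomorphic on $\bD$ and vanish at the origin, and their real parts are bounded above on compact sets. By the Borel--Carath\'eodory inequality they form a normal family. All limit points agree with $\cF_T$ on a real neighbourhood of the origin, so they coincide. This proves (1) and the identity $F_T=\cF_T$ for $|\p|<\ve_0$.

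The Taylor series of a holomorphic function on a polydisc converges on the whole polydisc. With the estimate on $\cF_T-\cF_T^{(n)}$ in Proposition \ref{prop:fix}, this completes (2).

Finally, for fixed densities $F_T$ is finite and differentiable in $\lambda\in\bR^{M+1}$. So (3) follows from the G\"artner--Ellis theorem. \qed

\section{Appendix A: The parabolic estimates}

We prove Proposition \ref{prop:pde}. On continuous maps from $(0,T)$ to $C^1[0,1]$ consider the norm
\[
 \|z\|=\sup_{0<t<T}\big(\|z(t)\|_{L^\infty}+\|z_y(t)\|_{L^1}+t^{1/2}\|z_y(t)\|_{L^\infty}\big).
\]
For $q$ we use the same norm with $T-t$ in place of $t$. We describe the estimates for $z$, since those for $q$ follow by time reversal.

Let $z^{\rm lin}$ solve the heat equation with initial value $z^0$ and boundary values $z_\pm$. Its derivative is the Neumann heat evolution of the measure $dz^0$, including the atoms at the endpoints. So $\|z^{\rm lin}\|\le C\ve$. With the Dirichlet Laplacian $\Delta_D$, the equation reads
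\begin{equation}\label{eq:duh}
 z(t)=z^{\rm lin}(t)+\int_0^te^{(t-s)\Delta_D}\,\mathcal N(s)\,ds,\qquad \mathcal N=-\frac{2qz_y^2}{1+zq}.
\end{equation}
If $\|z\|,\|q\|\le r\le\frac12$, then $\|\mathcal N(s)\|_{L^1}\le Cr^3s^{-1/2}$ and $\|\mathcal N(s)\|_{L^\infty}\le Cr^3s^{-1}$. We use the standard bounds
\[
 \|\partial_y^ke^{t\Delta_D}\|_{L^a\to L^b}\le Ct^{-(k+1/a-1/b)/2},\qquad k=0,1,\quad 1\le a\le b\le\infty .
\]
The first two terms in the norm of the integral in \eqref{eq:duh} are at most $Cr^3\int_0^t(t-s)^{-1/2}s^{-1/2}ds\le Cr^3$. The supremum of its derivative is at most
\[
 Cr^3\int_0^{t/2}(t-s)^{-1}s^{-1/2}ds+Cr^3\int_{t/2}^t(t-s)^{-1/2}s^{-1}ds\le Cr^3t^{-1/2}.
\]
The same estimates give a Lipschitz constant $Cr^2$. So the pair of equations has a unique fixed point in a small ball, of norm at most $C\ve$. It is holomorphic in the data and real for real data. Its limits at $t=0$ and $t=T$ exist by \eqref{eq:duh}.

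On the time interval of length $m(t)$ centred at $t$, both nonlinear terms are bounded by $C\ve/m(t)$. We rescale parabolically and apply the local $W^{2,1}_a$ estimates up to the lateral boundary, where the data are constant \cite[Chapter IV]{LSU}. They give H\"older bounds on $z,q,z_y,q_y$, and hence on the nonlinear terms. The Schauder estimates then give classical regularity and the bounds on $z_t$ and $q_t$. This proves (1) and (2).

These estimates also give compactness away from $t=0$ and $t=T$. By dominated convergence in \eqref{eq:duh}, every limit point of the solutions in (3) is the fixed point for the limiting data. This proves (3).

For the data in (4), the Picard iterates satisfy
\[
 \sup|z_y^{(n+1)}|\le\sup|z^0_y|+C\ve^2\sup|z^{(n)}_y| .
\]
So $z_y$ and $q_y$ are bounded uniformly in $T\le T_0$, and the equation for $q$ gives $|q(\cdot,0)-q^0|\le C\sqrt T$. The compatibility conditions hold at the corners, because the data are constant there. The global $W^{2,1}_a$ and Schauder estimates give H\"older bounds on the derivatives up to order $(2,1)$ on the closed rectangle. Continuity in $T$ follows from compactness and uniqueness. \qed

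\end{document}
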